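\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\alt}{Alt}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Characters of Locally Finite Groups]{On Characters and Invariant Random Subgroups of Locally Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

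\begin{abstract}
Vershik suggested that the characters of a sufficiently rich group are the measures of fixed point sets in its measure-preserving actions. We prove two forms of this principle for all countable locally finite groups. First, for every character $\chi$ there is a fixed point character $\psi$, twisted by phases, such that $1-\re\chi$ and $1-\re\psi$ agree up to an absolute multiplicative constant. Second, every character is exactly induced from an invariant random subgroup, with inducing characters that come from finitary linear groups over finite fields. The principle in its literal form fails for a simple locally finite group whose characters and invariant random subgroups both form the Poulsen simplex. As corollaries, we obtain a dimension-free version of Jordan's theorem, and we show that a group with a hyperlinear approximation by finite matrix groups is sofic modulo an abelian normal subgroup.
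\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countable group. An {\it invariant random subgroup (IRS)} of $G$ is a conjugation-invariant Borel probability measure on the compact space of subgroups of $G$. These measures are precisely the laws of stabilizers in probability-preserving actions \cite{AGV}. A {\it character} of $G$ is a positive definite class function $\chi$ with $\chi(e)=1$. An IRS $\varphi$ defines the character
$$\chi_\varphi(g)=\varphi(\{H: g\in H\}),$$
which is the measure of the fixed point set of $g$ in any action realizing $\varphi$. Vershik \cite{V1} proposed that for sufficiently rich groups all characters should arise in this way. Dudko and Medynets \cite{DM17} ask for which groups this is so.

The answer is known for several families. For the finitary symmetric group the formula holds once a sign is inserted \cite{VK,V2}. It holds without a sign for inductive limits of finite alternating groups other than $\alt(\mathbb N)$, by work of Leinen--Puglisi \cite{LP}, Thomas--Tucker-Drob \cite{TT} and Thomas \cite{Th}. Dudko and Medynets \cite{DM13,DM17} proved it for simple block-diagonal limits of symmetric groups with finitely many ergodic measures. Zheng \cite{Zh} and Dudko--Medynets \cite{DM26} later treated the IRSs and the characters of full groups of general Cantor minimal systems, and Atar--Levit \cite{AL} treated the finitary special linear groups. All these results rest on an explicit classification for the family in question.

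In this paper we consider all locally finite groups at once. Call $f:G\to\mathbb C$ a {\it local character} if it is a character of some subgroup, extended by zero. Let $H_f$ be the subgroup generated by $\{g:f(g)\neq0\}$. The local characters form a compact space $\LL(G)$ on which $G$ acts by conjugation. If $\nu$ is an invariant probability measure on $\LL(G)$, then $H_f$ is an IRS, and the barycenter
\begin{equation}\label{EqInduced}
\psi(g)=\int_{\{f\,:\,g\in H_f\}}f(g)\,d\nu(f)
\end{equation}
is a character of $G$. We say that $\psi$ is {\it monomial} if $\nu$ can be chosen on the closed set $\MM(G)$ of those $f$ that restrict to a homomorphism $H_f\to\mathbb T$. Thus, a monomial character is Vershik's formula with a phase attached to each fixed point. The characters $\chi_\varphi$ are those in which all phases equal $1$.

Our first result says that Vershik's principle, with phases, always holds up to a constant.

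\begin{theorem}\label{TheoremA}
There is an absolute constant $C$ with the following property. For every character $\chi$ of a finite or countable locally finite group $G$ there is a monomial character $\psi$ of $G$ such that
$$C^{-1}\,(1-\re\chi(g))\leq 1-\re\psi(g)\leq C\,(1-\re\chi(g))\quad\mbox{for all }g\in G.$$
\end{theorem}

If $\pi$ is the tracial representation associated with $\chi$, then $1-\re\chi(g)=\frac12\|\pi(g)-1\|_2^2$. So the theorem describes, up to bi-Lipschitz equivalence, every pseudometric that a locally finite group can inherit from a finite von Neumann algebra. Faithful one-dimensional characters of large cyclic groups show that the phases cannot be omitted.

The second result is an exact formula. A group of linear maps is {\it finitary} if $a-1$ has finite rank for each of its elements $a$. Call a character $\phi$ of a group $H$ {\it basic} if
\begin{itemize}
\item its values lie in $[0,1-\delta]\cup\{1\}$ for some $\delta>0$, and
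\item the quotient of $H$ by $\ker\phi=\{g:\phi(g)=1\}$ is an extension of an abelian normal subgroup by a finitary linear group over a finite field.
\end{itemize}

\begin{theorem}\label{TheoremB}
Let $\chi$ be a character of a countable locally finite group $G$. Then $\chi$ is the barycenter \eqref{EqInduced} of an invariant probability measure $\nu$ on $\LL(G)$ such that, for $\nu$-almost every $f$, the restriction of $|f|^2$ to $H_f$ is a finite or countable product of basic characters. If $\chi$ is indecomposable, then $\nu$ can be chosen ergodic.
\end{theorem}

Hence abelian and finitary linear quotients of invariant random subgroups are the only possible obstructions to Vershik's formula. In \cite{DM17} the IRSs were derived from the characters. The following criterion goes in the opposite direction.

\begin{corollary}\label{CorollaryCriterion}
Let $G$ be a countable locally finite group. Suppose that for every IRS of $G$ almost every subgroup is perfect and has no non-trivial finitary representation over a finite field. Then every character of $G$ equals $\chi_\varphi$ for some IRS $\varphi$.
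\end{corollary}

Simplicity of $G$ alone is not enough, and one cannot take $\psi=\chi$ in Theorem \ref{TheoremA}. Recall that the Poulsen simplex is the unique non-trivial metrizable Choquet simplex with dense extreme points \cite{LOS}. It appears in the study of IRSs and characters of free groups \cite{Bo,OSV}.

\begin{theorem}\label{TheoremC}
There is a countable simple locally finite group $G$ such that
\begin{enumerate}
\item the simplex of characters and the simplex of IRSs of $G$ are both the Poulsen simplex;
\item some indecomposable character of $G$ is not monomial.
\end{enumerate}
\end{theorem}

Theorem \ref{TheoremA} also has consequences outside the theory of locally finite groups. The usual proof of Jordan's theorem shows that unitary matrices which are close to $1$ in operator norm and generate a finite group must commute. We obtain a version for the unnormalized Hilbert--Schmidt norm.

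\begin{corollary}\label{CorollaryJordan}
If $g_1,\ldots,g_k\in U(d)$ generate a finite group, then they are simultaneously diagonalizable on an invariant subspace of codimension at most $C^2\sum_i\|g_i-1\|_{HS}^2$.
\end{corollary}

\begin{corollary}\label{CorollarySofic}
Suppose that a countable group $\Gamma$ embeds into a metric ultraproduct of finite subgroups $F_n\leq U(d_n)$ with the normalized Hilbert--Schmidt metrics. Then $\Gamma$ has an abelian normal subgroup with sofic quotient.
\end{corollary}

Transpositions in $\sym(d)$ show that Corollary \ref{CorollaryJordan} is optimal up to the constant. A version whose constant depends on $k$ follows from the commutator theorem of Nikolov--Segal \cite{NS}. Compare Nikolov--Schneider--Thom \cite{NST}, who used that theorem to rule out finite approximations of non-abelian connected Lie groups.

The proofs of Theorems \ref{TheoremA} and \ref{TheoremB} depend on the classification of finite simple groups. They begin with the classical splitting of a primitive representation into tensor factors. Guralnick and Tiep \cite{GT} combined this splitting with Gluck's character bounds to study Hilbert--Schmidt distances in primitive groups, and their work is the closest to ours on the finite side. Comparing irreducible representations of symmetric groups with induced ones goes back to Vershik--Kerov \cite{VK}, and Roichman's bound was applied to inductive limits in \cite{Th}. Here we need estimates that are uniform in the number of tensor factors, together with a variational argument that turns approximate induction into exact induction.

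Section \ref{SectionPreliminaries} collects definitions and the character bounds that we quote. Section \ref{SectionFactors} analyzes primitive representations of finite groups. The results stated above are proved in Section \ref{SectionMain}.

\section{Preliminaries}\label{SectionPreliminaries}

All characters and traces are normalized to equal $1$ at the identity. We write $[g,x]=gxg^{-1}x^{-1}$, and $\E_{x\in B}$ denotes the average over a finite set $B$.

\begin{remark}\label{RemarkLocal}
(1) A positive definite function $f$ with $f(e)=1$ is a local character if and only if $f(x)\big(f(xgx^{-1})-f(g)\big)=0$ for all $x,g\in G$. It lies in $\MM(G)$ if and only if, in addition, $|f|$ takes only the values $0$ and $1$. Hence $\LL(G)$ and $\MM(G)$ are compact under pointwise convergence.

(2) Let $G$ be an increasing union of finite groups $G_n$. Extension by zero embeds $\LL(G_n)$ into $\LL(G)$. If $\nu_n$ is a $G_n$-invariant probability measure on $\LL(G_n)$, then every weak limit point of $(\nu_n)$ is $G$-invariant.

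(3) An irreducible representation of a finite group is {\it primitive} if it is not induced from a proper subgroup. Every irreducible representation of a finite group $F$ is induced from a primitive representation of some $K\leq F$. If $\theta$ is the character of the latter, extended by zero, then the induced character is $g\mapsto\E_{x\in F}\,\theta(xgx^{-1})$. Consequently, every local character of a finite group is a convex combination of characters of primitive representations of subgroups, extended by zero.
\end{remark}

Let $V$ be a finite-dimensional Hilbert space. We identify $PU(V)$ with the group of $*$-automorphisms of $\End(V)$. For $g\in PU(V)$ with a lift $\tilde g\in U(V)$, set
$$t(g)=|\tr\tilde g|,\qquad \|g\|=\sqrt{1-t(g)}.$$
Then $t(g)^2$ is the normalized trace of $g$ acting on $\End(V)$.

\begin{lemma}\label{LemmaCommutator}
The function $\|\cdot\|$ is subadditive and invariant under conjugation and inversion. For every $g\in PU(V)$ and every finite subgroup $B\leq PU(V)$,
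$$t(g)^2\leq\E_{x\in B}\,t([g,x]).$$
\end{lemma}
\begin{proof}
The first claim holds because $\sqrt2\,\|g\|$ is the normalized Hilbert--Schmidt distance from $\tilde g$ to the unitary scalars. For the second, $y=\E_{x\in B}\,\tilde x\tilde g\tilde x^{-1}$ is the orthogonal projection of $\tilde g$ onto the $B$-fixed elements of $\End(V)$. Hence $t(g)^2=|\tr y|^2\leq\tr(yy^*)=\tr(y\tilde g^{-1})$.
\end{proof}

For a partition $\lambda$ of $n$, let $V_\lambda$ be the corresponding irreducible representation of $\sym(n)$, let $\chi_\lambda$ be its character, and let $\lambda'$ be the conjugate partition.

\begin{theorem}[Roichman \cite{Ro}]\label{TheoremRoichman}
There are constants $b>0$ and $0<q_0<1$ such that, whenever $n>4$ and $g\in\sym(n)$ moves $s$ points,
$$|\chi_\lambda(g)|\leq\max\{q_0,\lambda_1/n,\lambda_1'/n\}^{bs}.$$
\end{theorem}

Let $S$ be a finite simple classical group with natural module $M$. For $x\in S$, let $\supp(x)$ be the codimension of the largest eigenspace, over the algebraic closure, of a lift of $x$ to $GL(M)$. This function is subadditive and invariant under conjugation and inversion.

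\begin{theorem}[Gluck \cite{Gl}; Larsen--Shalev--Tiep {\cite[Theorem 1.2.1]{LST}}]\label{TheoremLie}
There is a constant $C_0$ such that the following holds for all but finitely many finite simple groups $S$ of Lie type over $\mathbb F_q$. In every irreducible projective representation of $S$ of dimension at least $2$, every $x\neq e$ satisfies
\begin{enumerate}
\item $t(x)\leq C_0q^{-1/2}$;
\item $t(x)\leq 2^{-\sqrt{\supp(x)}/481}$, if $S$ is classical.
\end{enumerate}
\end{theorem}

Only finitely many exceptional groups have bounded $q$. So there is an absolute constant $\gamma<1$ such that $t(x)\leq\gamma$ for all such $S$ and $x$.

\section{Primitive Representations and Their Tensor Factors}\label{SectionFactors}

In this section we split a primitive representation into tensor factors of two kinds. A factor of the first kind is close to an induced representation of a symmetric group. In a factor of the second kind no non-trivial element is close to the identity.

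\begin{definition}
A {\it block} is a pair $(V,S)$, where $\dim V\geq2$ and $S\leq PU(V)$ is a finite group, either non-abelian simple or elementary abelian, whose lifts span $\End(V)$. We denote by $N(S)$ the normalizer of $S$ in $PU(V)$.
\end{definition}

\begin{remark}\label{RemarkBlocks}
An element of $PU(V)$ that centralizes $S$ multiplies the lifts of $S$ by a homomorphism $S\to\mathbb T$, and it is determined by this homomorphism. If $S$ is non-abelian, it follows that $N(S)$ embeds into $\mathrm{Aut}(S)$. If $S$ is abelian, the commutator pairing $S\times S\to\mathbb T$ is non-degenerate, since $\End(V)$ has trivial center. In that case $S$ is its own centralizer, $t(x)=0$ for all $x\in S\setminus\{e\}$, and $|S|=(\dim V)^2$.
\end{remark}

\begin{lemma}\label{LemmaDecomposition}
Let $\pi:K\to U(V)$ be a primitive representation of a finite group. Then $V=\bigotimes_{i\in I}V_i$ for some blocks $(V_i,S_i)$ such that conjugation by $\pi(K)$ permutes the pairs $(\End(V_i),S_i)$.
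\end{lemma}
\begin{proof}
The algebra $A=\End(V)$ has no $K$-invariant commutative unital $*$-subalgebra except $\mathbb C$, because the minimal projections of such a subalgebra form a system of imprimitivity. We prove the lemma, by induction on $\dim A$, for every action of $K$ on a matrix algebra $A$ with this property.

Assume $A\neq\mathbb C$. The image of $K$ in $PU(V)$ is then non-trivial, so it has a minimal normal subgroup $N$. The lifts of $N$ span an invariant $*$-subalgebra $B\neq\mathbb C$. The center of $B$ is invariant, hence trivial. Thus $A=B\otimes B'$, where $B$ and its commutant $B'$ are invariant matrix algebras, and $N$ acts faithfully on $B$.

If $N$ is elementary abelian, then $B$ and $N$ form a block. Otherwise $N=S_1\times\cdots\times S_r$ with $S_j$ non-abelian simple. Lifts of distinct $S_j$ commute, because their commutators define a bihomomorphism of perfect groups into $\mathbb T$. So the algebras $B_j$ spanned by the lifts of $S_j$ commute and generate $B$. Their centers are central in $B$, and therefore $B=\bigotimes_jB_j$. The group $K$ permutes the pairs $(B_j,S_j)$. It remains to apply the induction hypothesis to $B'$.
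\end{proof}

We call $(K,\pi)$, together with such a decomposition, a {\it primitive datum}. We write $\theta$ for the character of $\pi$ and put $d_i=\dim V_i$. If $g\in K$ fixes $i\in I$, it acts on $\End(V_i)$ by an element $g_i\in N(S_i)$. We say that $g$ {\it affects} $i$ if $gi\neq i$ or $g_i\neq e$.

For a $g$-invariant set $J\subset I$, let $\phi_J(g)\geq0$ be the normalized trace of $g$ on $\bigotimes_{i\in J}\End(V_i)$. It is a product over the cycles of $g$ in $J$. A fixed index $i$ contributes $t(g_i)^2$, and a cycle of length $m\geq2$ through $i$ contributes at most $d_i^{2-2m}\leq d_i^{-m}$. Therefore,
\begin{equation}\label{EqTrace}
|\theta(g)|^2=\phi_I(g)\leq\prod_{gi=i}t(g_i)^2\prod_{gi\neq i}d_i^{-1}.
\end{equation}
In particular, $|\theta(g)|\leq1/d_i$ whenever $g$ moves $i$.

Let $\lambda$ be a partition of $n$, put $k=n-\lambda_1$, and let $\bar\lambda$ be the partition of $k$ obtained by deleting the first row. Set
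$$W_\lambda=\mathrm{Ind}_{\sym(n-k)\times\sym(k)}^{\sym(n)}(1\boxtimes V_{\bar\lambda}),$$
and let $\tilde\chi_\lambda$ be its character. The space $W_\lambda$ is a direct sum of subspaces of equal dimension, indexed by the $k$-subsets $Y$ of $\{1,\ldots,n\}$. A permutation that fixes $Y$ pointwise acts trivially on the summand indexed by $Y$.

\begin{lemma}\label{LemmaThin}
There are absolute constants $0<\kappa\leq1/2$ and $0<\eps_0\leq1/200$ with the following property. Suppose that $1\leq k\leq\eps n$ with $\eps\leq\eps_0$, and that $g\in\sym(n)$ moves $s$ points. Put $w=ks/n$ and $u=\min\{1,w\}$. Then $\dim V_\lambda\geq1/(2\eps)$, and
\begin{enumerate}
\item $1-\chi_\lambda(g)\leq4w$;
\item $|\chi_\lambda(g)-\tilde\chi_\lambda(g)|\leq8\eps u$;
\item $|\chi_\lambda(g)|\leq e^{-\kappa u}$ and $|\tilde\chi_\lambda(g)|\leq e^{-\kappa u}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Pieri's rule, $W_\lambda$ contains $V_\lambda$, and all its constituents $V_\mu$ have $\mu_1\geq n-k$. The hook length formula gives
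\begin{equation}\label{EqHook}
\frac{\dim V_\lambda}{\dim W_\lambda}=\prod_{j=1}^k\Big(1+\frac{\bar\lambda_j'}{n-k-j+1}\Big)^{-1}\geq1-\frac{k}{n-2k}\geq1-2\eps.
\end{equation}
Hence $\dim V_\lambda\geq\frac12\binom nk\geq n/2\geq1/(2\eps)$.

A uniformly random $k$-subset meets the support of $g$ with probability at most $w$, so $1-\tilde\chi_\lambda(g)\leq2w$. The character $\tilde\chi_\lambda$ is a convex combination of real characters in which $\chi_\lambda$ has weight at least $1/2$. This gives (1).

Inequality (1) applies to every constituent $V_\mu$ of $W_\lambda$. So all the values $\chi_\mu(g)$ lie in $[1-4u,1]$, and (2) follows from \eqref{EqHook}.

Put $2\kappa=\min\{1,b(1-q_0)\}$ and $\eps_0=\kappa/100$. We have $\lambda_1'\leq\lambda_1$ and $\max\{q_0,1-k/n\}\leq1-(1-q_0)k/n$. Thus Theorem \ref{TheoremRoichman} yields $|\chi_\lambda(g)|\leq e^{-2\kappa u}$. Finally, $e^{-\kappa u}-e^{-2\kappa u}\geq\kappa u/3\geq8\eps u$, so (3) follows from (2).
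\end{proof}

\begin{definition}
Let $0<\eps\leq\eps_0$. A block $(V,S)$ is {\it $\eps$-thin} if $S\cong\alt(n)$ and its projective representation on $V$ is the restriction of some $V_\lambda$ with $1\leq n-\lambda_1\leq\eps n$. Otherwise the block is {\it $\eps$-thick}.
\end{definition}

For a thin block the partition $\lambda$ is uniquely determined, and $N(S)=\sym(n)$ acts through $V_\lambda$. The next lemma describes the thick blocks.

\begin{lemma}\label{LemmaThick}
For every $0<\eps\leq\eps_0$ and $c>0$ there are $\delta=\delta(\eps)\in(0,1/2]$ and $r=r(\eps,c)$ such that the following holds for every $\eps$-thick block $(V,S)$ and every $g\in N(S)$.
\begin{enumerate}
\item If $g\neq e$, then $t(g)\leq1-\delta$.
\item If $t(g)\geq c$, $\dim V>r$, and $g$ does not centralize $S$, then one of the following holds:
\begin{enumerate}
\item $S$ is abelian and $|[g,S]|\leq r$;
\item $S$ is alternating and $g$ acts on it as a permutation moving at most $r$ points;
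\item $S$ is classical, with natural module $M$ over a field of size at most $r$, and $g$ acts on $S$ as conjugation by some $a\in GL(M)$ with $\rk(a-1)\leq r$.
\end{enumerate}
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose first that $S$ is abelian. By Lemma \ref{LemmaCommutator} and Remark \ref{RemarkBlocks},
$$t(g)^2\leq[S:C_S(g)]^{-1}=|[g,S]|^{-1}.$$
If $g\neq e$ centralizes $S$, then $g\in S$ and $t(g)=0$. Both claims follow.

A given simple group occurs in only finitely many blocks, up to equivalence, and their normalizers are finite. So we may discard finitely many simple groups. By the classification, it remains to treat $\alt(n)$ with $n\geq9$ and the groups covered by Theorem \ref{TheoremLie}.

\smallskip
{\it Alternating groups.} Here $N(S)\leq\sym(n)$. We claim that there is $\beta=\beta(\eps)<1$ such that
\begin{equation}\label{EqInvolution}
t(h)\leq\beta^j\quad\mbox{if $h$ is a product of $2j$ disjoint transpositions.}
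\end{equation}
Suppose that $V$ lifts to a linear representation of $\alt(n)$. Then it is a constituent of some $V_\lambda$ with $\lambda_1'\leq\lambda_1<(1-\eps)n$. The class of $h\neq e$ does not split in $\alt(n)$, so $t(h)=|\chi_\lambda(h)|$, and Theorem \ref{TheoremRoichman} applies. Otherwise $V$ is a faithful representation of the double cover. Write $h=(1\,2)(3\,4)h'$, where $h'$ is supported on the remaining points. A lift of $(1\,3)(2\,4)$ anticommutes with the lifts of $(1\,2)(3\,4)$ and commutes with the lifts of the even permutation $h'$. Hence $t(h)=0$. This proves \eqref{EqInvolution}.

Let $g\neq e$. Choose a $3$-cycle $x$ that does not commute with $g$. Then $[g,x]$ moves at most six points. If the support of a $3$-cycle $y$ contains exactly one of them, then $[[g,x],y]$ is a $3$-cycle. A double transposition is a product of two $3$-cycles, so $\sqrt{1-\beta}\leq8\|g\|$. This proves (1).

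If $g$ moves $s$ points, there is a set $Y$ with $|Y|\geq s/3$ and $gY\cap Y=\varnothing$. Let $B$ be generated by $m=\lfloor s/12\rfloor$ disjoint double transpositions supported in $Y$. If $x$ is a product of $j$ of these generators, then $[g,x]$ is a product of $4j$ disjoint transpositions. By Lemma \ref{LemmaCommutator} and \eqref{EqInvolution}, $t(g)^2\leq((1+\beta)/2)^m$. This proves (2).

\smallskip
{\it Groups of Lie type.} Let $g\neq e$. Then $C_S(g)$ is a proper subgroup, and Lemma \ref{LemmaCommutator} gives $t(g)^2\leq(1+\gamma)/2$. This proves (1).

For (2) we may assume that $|S|$ is large in terms of $c$, because $|S|\geq(\dim V)^2$. Then every proper subgroup of $S$ has index greater than $4/c^2$. By Lemma \ref{LemmaCommutator}, a proportion at least $c^2/2$ of the elements $x\in S$ satisfy $[g,x]\neq e$ and $t([g,x])\geq c^2/4$. By Theorem \ref{TheoremLie}(1), the field has bounded size. So $S$ is classical, and its natural module $M$ has large dimension.

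By Theorem \ref{TheoremLie}(2), there is $r_1=r_1(c)$ such that $X=\{x:\supp([g,x])\leq r_1\}$ has density at least $c^2/2$. The identity $[g,xy]=[g,x]\cdot x[g,y]x^{-1}$ shows that $x\mapsto\supp([g,x])$ is subadditive and symmetric. Thus $X$ is symmetric and contains $e$. It generates $S$, since proper subgroups have large index. The Cayley graph has diameter at most $3|S|/|X|$, because the translates of $X$ at every third vertex of a geodesic are disjoint. Hence $\supp([g,x])\leq r_2$ for all $x\in S$, where $r_2$ depends only on $c$.

Let $\tilde S\leq GL(M)$ be the quasisimple group lying over $S$, and assume $\dim M>3r_2$. For $x\in\tilde S$ with image $\bar x\in S$, the element $g\bar xg^{-1}$ has a unique lift $\sigma(x)\in GL(M)$ with $\rk(\sigma(x)-x)\leq r_2$. The matrices $\sigma(xy)$ and $\sigma(x)\sigma(y)$ are proportional and differ in rank by at most $3r_2$, so they are equal. Thus $\sigma$ is an irreducible representation of $\tilde S$.

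We finish with an averaging argument in the spirit of Bergman--Lenstra \cite{BL}. Let $\tilde S$ act on $M\oplus M$ by $x\oplus\sigma(x)$, and let $\Delta$ be the diagonal. Every $x\Delta$ meets $\Delta$ in codimension at most $r_2$, hence in index at most some $D=D(c)$. Let $W$ be the span of the vectors that belong to $x\Delta$ for a proportion at least $1/(2D)$ of all $x$. This is a submodule. On average, a vector of $\Delta$ belongs to a proportion at least $1/D$ of the spaces $x\Delta$. Therefore, $[\Delta:\Delta\cap W]\leq2D$.

If $m$ of the vectors spanning $W$ are independent modulo $\Delta$, then some $x\Delta$ contains at least $m/(2D)$ of them. So $m\leq2Dr_2$. Since $\dim M$ is large, $W$ is a proper submodule that meets $\Delta$ non-trivially. It is therefore the graph of an isomorphism $a$ with $axa^{-1}=\sigma(x)$. The fixed space of $a$ has index at most $2D$ in $M$, which gives (2c).
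\end{proof}

Fix a primitive datum and $\eps\leq\eps_0$, and let $T\subset I$ index the $\eps$-thin blocks. For $i\in T$ identify $V_i$ with $V_{\lambda_i}$, where $\lambda_i$ is a partition of $n_i$, and put $k_i=n_i-(\lambda_i)_1$. An element $g\in K$ carries a thin block to one with the same partition, by an isomorphism that is implemented by a unique element of $\sym(n_i)$. Hence $K$ maps homomorphically to a product of wreath products $\sym(n)\wr\sym(T_\lambda)$, where $T_\lambda=\{i\in T:\lambda_i=\lambda\}$.

This product has natural linear representations on $\bigotimes_{i\in T}V_{\lambda_i}$ and on $\bigotimes_{i\in T}W_{\lambda_i}$. Let $\rho$ and $\tilde\rho$ be their pullbacks to $K$. Since $\rho$ and $\pi$ induce the same action on $\bigotimes_{i\in T}\End(V_i)$, we have
$$\pi=\rho\otimes\pi'$$
for a linear representation $\pi'$ of $K$ on the product of the thick blocks.

Suppose that $g\in K$ fixes $T$ pointwise and that $g_i$ moves $s_i$ points. Put $w_i=k_is_i/n_i$ and $u_i=\min\{1,w_i\}$, and define
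$$\wt_\eps(g)=\min\Big\{1,\sum_{i\in T}w_i\Big\}.$$
For all other $g$ put $\wt_\eps(g)=1$. Note that $\wt_\eps(g)$ does not increase when $\eps$ decreases. If $g$ fixes $T$ pointwise, then $\tr\rho(g)=\prod_{i\in T}\chi_{\lambda_i}(g_i)$ and $\sum_iu_i\geq\wt_\eps(g)$. So Lemma \ref{LemmaThin} gives
\begin{equation}\label{EqWeight}
\tfrac\kappa2\wt_\eps(g)\leq1-|\tr\rho(g)|\leq1-\tr\rho(g)\leq4\wt_\eps(g).
\end{equation}

\begin{lemma}\label{LemmaRefinement}
For every primitive datum and every $\eps\leq\eps_0$ there is a random local character $f'$ of $K$ such that, for all $g\in K$,
$$|\E f'(g)-\theta(g)|=O(\eps),\qquad\E|f'(g)|^2\geq\big(1+\kappa\wt_\eps(g)\big)|\theta(g)|^2-O(\eps).$$
The implied constants are absolute.
\end{lemma}
\begin{proof}
The representation $\tilde\rho\otimes\pi'$ permutes a family of summands of equal dimension. They are indexed by the tuples $\mathbf Y=(Y_i)_{i\in T}$, where $Y_i$ is a $k_i$-subset of $\{1,\ldots,n_i\}$. Choose $\mathbf Y$ uniformly at random. Let $f'$ be the character of its stabilizer on the corresponding summand, extended by zero. Then $\E f'$ is the character of $\tilde\rho\otimes\pi'$.

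If $g$ moves a thin block, then $|\theta(g)|$ and $|\E f'(g)|$ are at most $2\eps$, by \eqref{EqTrace} and its analogue for $\tilde\rho$. Both claims follow in this case.

Now let $g$ fix $T$ pointwise, and put $\Sigma=\sum_iu_i$. Replacing the factors one at a time and using Lemma \ref{LemmaThin}, we get
$$|\E f'(g)-\theta(g)|\leq\Big|\prod_i\tilde\chi_{\lambda_i}(g_i)-\prod_i\chi_{\lambda_i}(g_i)\Big|\leq\sum_i8\eps u_ie^{-\kappa(\Sigma-u_i)}\leq\frac{8\eps}\kappa.$$
The probability that $g_i$ preserves $Y_i$ equals $\tilde\chi_{(n_i-k_i,k_i)}(g_i)$, which is at most $e^{-\kappa u_i}$. So $f'(g)\neq0$ with probability at most $e^{-\kappa\Sigma}$. By the Cauchy--Schwarz inequality,
$$\E|f'(g)|^2\geq e^{\kappa\Sigma}\,|\E f'(g)|^2\geq(1+\kappa\wt_\eps(g))\,|\E f'(g)|^2.$$
Together with the previous estimate, this completes the proof.
\end{proof}

\section{Proof of the main results}\label{SectionMain}

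\begin{proof}[Proof of Theorem \ref{TheoremA}]
Take $\eps=\eps_0$, $\delta=\delta(\eps_0)$, and $C=\max\{1/\delta,\,1+8/\kappa\}$.

We start with a primitive datum $(K,\pi)$. Let $K_0$ be the subgroup of elements that fix $I$ pointwise and affect no thick block. On $K_0$ the representation $\pi'$ is scalar, given by a homomorphism $\xi:K_0\to\mathbb T$. For each $i\in T$ choose $k_i$ points of $\{1,\ldots,n_i\}$, uniformly and independently. Let $f\in\MM(K)$ be the restriction of $\xi$ to the subgroup of $K_0$ fixing all chosen points, extended by zero. We claim that
\begin{equation}\label{EqCompare}
C^{-1}(1-\re\theta(g))\leq1-\re\E f(g)\leq C(1-\re\theta(g))\quad\mbox{for all }g\in K.
\end{equation}

If $g\notin K_0$, then $\E f(g)=0$. Moreover $|\theta(g)|\leq1-\delta$, by \eqref{EqTrace} and Lemma \ref{LemmaThick}(1). So \eqref{EqCompare} holds.

If $g\in K_0$, then $\theta(g)=\xi(g)x_1$ and $\E f(g)=\xi(g)x_2$, where
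$$x_1=\tr\rho(g),\qquad x_2=\prod_{i\in T}(1-s_i/n_i)^{k_i}.$$
We have $1-\sum_iw_i\leq x_2\leq\exp(-\sum_iw_i)$ and $x_2\geq0$. Hence $x_2$ satisfies the same bounds \eqref{EqWeight} as $x_1$. Thus both numbers $1-\re(\xi(g)x_1)$ and $1-\re(\xi(g)x_2)$ are at least $\frac\kappa2\wt_\eps(g)$, and they differ by at most $4\wt_\eps(g)$. Each is therefore at most $1+8/\kappa$ times the other. This proves \eqref{EqCompare}.

Now let $G$ be finite. Inequality \eqref{EqCompare} survives extension by zero from $K$ to $G$, and it survives convex combinations. By Remark \ref{RemarkLocal}(3), we obtain a probability measure on $\MM(G)$ whose barycenter satisfies the required inequalities with respect to $\chi$. Since $\chi$ is a class function, we may average this measure over conjugation and make it invariant.

Finally, let $G$ be an increasing union of finite groups $G_n$. Apply the finite case to each $\chi|_{G_n}$, and take a weak limit point of the resulting measures as in Remark \ref{RemarkLocal}(2).
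\end{proof}

The proof of Theorem \ref{TheoremB} has two parts. We first describe the limits of primitive data in which the very thin blocks make no contribution. Put $\eps_m=\eps_0/m$. For a primitive datum with $K\leq G$ we extend $\theta$ by $0$ and $\wt_\eps$ by $1$ to all of $G$.

\begin{proposition}\label{PropositionLimit}
Let $(K_n,\pi_n)$ be primitive data with $K_n\leq G$, whose characters $\theta_n$ converge pointwise to $f\in\LL(G)$. Suppose that their weights satisfy
\begin{equation}\label{EqTight}
\lim_{m\to\infty}\lim_{n\to\infty}\wt^{(n)}_{\eps_m}(g)=0\quad\mbox{whenever }f(g)\neq0.
\end{equation}
Then $|f|^2$, restricted to $H_f$, is a finite or countable product of basic characters.
\end{proposition}
\begin{proof}
Write $H=H_f$, and call $g$ a {\it generator} if $f(g)\neq0$. Every element of $H$ lies in $K_n$ for all large $n$.

For a generator $g$, the numbers $|\theta_n(g)|$ are eventually bounded away from zero. By \eqref{EqTrace} and Lemma \ref{LemmaThick}(1), the following quantities are bounded in $n$:
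\begin{itemize}
\item the dimensions of the blocks moved by $g$;
\item for each fixed $m$, the number of $\eps_m$-thick blocks affected by $g$.
\end{itemize}
A block moved or affected by $gh$ is, respectively, moved or affected by $g$ or by $h$. So these quantities are bounded for every $g\in H$.

Fix a non-principal ultrafilter $\omega$, and let $I$ be the ultraproduct of the index sets $I_n$. The group $H$ acts on $I$. We transfer the words ``affects'' and ``$\eps_m$-thick'' to $I$ along $\omega$. For $i=(i_n)\in I$, let $S_i$ be the ultraproduct of the groups $S_{i_n}$.

Let $O\subset I$ be an orbit whose members are $\eps_m$-thick for some $m$. Each $g\in H$ affects a finite, $g$-invariant subset of $O$. Represent this subset by sets $J_n\subset I_n$, and put
$$\phi_O(g)=\lim_\omega\phi_{J_n}(g).$$
Enlarging the subset by unaffected members does not change this value. Given finitely many elements of $H$, the union of the subsets they affect is invariant under the group they generate. On that group $\phi_O$ is a limit of characters. Hence $\phi_O$ is a character of $H$.

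We check that $\phi_O$ is basic. If $g$ affects a member of $O$, then $0\leq\phi_O(g)\leq1-\delta(\eps_m)$, and otherwise $\phi_O(g)=1$. Let $R$ be the kernel of the action of $H$ on $\bigsqcup_{i\in O}S_i$. By Remark \ref{RemarkBlocks}, the group $R/\ker\phi_O$ is abelian. It remains to show that $H/R$ is a finitary linear group over a finite field.

Suppose that the blocks in $O$ have finite dimension along $\omega$. Then the groups $S_i$ are finite, by Remark \ref{RemarkBlocks} in the abelian case and by Jordan's theorem in the simple case. So $H/R$ is a group of finitely supported permutations, which is finitary linear over $\mathbb F_2$.

Suppose that the dimension tends to infinity along $\omega$. Then $O=\{i\}$, and we may assume $H\neq R$. Lemma \ref{LemmaThick}(2) applies to each generator outside $R$. In case (a), $S_i$ is a vector space over a finite prime field, on which $H/R$ acts finitarily. In case (b), $H/R$ is again a group of finitely supported permutations. In case (c), every $g\in H$ acts on $S_{i_n}$ as conjugation by some $a_n(g)\in GL(M_n)$ with $\rk(a_n(g)-1)$ bounded, because this property passes to products. Two such choices differ by a scalar, so they agree along $\omega$, since $\dim M_n\to\infty$. Thus $g\mapsto(a_n(g))$ is a finitary representation on the ultraproduct of the $M_n$, with kernel $R$. Hence $\phi_O$ is basic.

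Let $\rho_{n,m}$ be the representation $\rho$ of $K_n$ associated with $\eps_m$. Splitting the blocks into thin and thick ones, we obtain for $g\in H$
$$|f(g)|^2=\lim_\omega|\tr\rho_{n,m}(g)|^2\cdot\prod_{O\ \eps_m\text{-thick}}\phi_O(g).$$
Only finitely many factors of the product differ from $1$. For a generator $g$, the first term tends to $1$ as $m\to\infty$, by \eqref{EqWeight} and \eqref{EqTight}. By the subadditivity in Lemma \ref{LemmaCommutator}, the same holds for every $g\in H$. Therefore $|f|^2=\prod_O\phi_O$ on $H$. As $H$ is countable, only countably many $\phi_O$ are non-trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoremB}]
Write $G=\{g_1,g_2,\ldots\}$ as an increasing union of finite groups $G_n$. Let $\mathcal P$ be the set of invariant probability measures on $\LL(G)$ with barycenter $\chi$. It is compact and contains the Dirac measure at $\chi$. Choose $\nu_0\in\mathcal P$ maximizing the continuous functional
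$$\Phi(\nu)=\sum_j2^{-j}\int|f(g_j)|^2\,d\nu(f).$$

Sample $f$ from $\nu_0$, restrict it to $G_n$, and decompose the restriction as in Remark \ref{RemarkLocal}(3). Then conjugate by an independent, uniformly random element of $G_n$. This gives a random primitive datum inside $G_n$ with $G_n$-invariant law. Its character $\theta_n$ satisfies, for $g\in G_n$,
$$\E\theta_n(g)=\chi(g),\qquad\E|\theta_n(g)|^2\geq\int|f(g)|^2\,d\nu_0(f).$$
The second relation is Jensen's inequality.

Pass to a subsequence along which the random vectors $\big(\theta_n,(\wt^{(n)}_{\eps_m}(g))_{m,g}\big)$ converge in law to some $\big(f,(\wt_m(g))_{m,g}\big)$. Let $\nu$ be the law of $f$. Then $\nu\in\mathcal P$ and $\Phi(\nu)\geq\Phi(\nu_0)$, so $\nu$ also maximizes $\Phi$. We claim that
\begin{equation}\label{EqVanish}
\lim_{m\to\infty}\E\big[\wt_m(g)|f(g)|^2\big]=0\quad\mbox{for every }g\in G.
\end{equation}

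The expectations do not increase with $m$. Suppose that for $g=g_j$ they all exceed some $\alpha>0$. Choose $n_m\to\infty$ with
$$\E\big[\wt^{(n_m)}_{\eps_m}(g_j)\,|\theta_{n_m}(g_j)|^2\big]>\alpha.$$
Apply Lemma \ref{LemmaRefinement}, with $\eps=\eps_m$, to the $n_m$-th random datum. Conjugating once more by an independent random element of $G_{n_m}$, we may assume that the resulting random local character has $G_{n_m}$-invariant law. Let $\nu'$ be a weak limit point of these laws. Since $\eps_m\to0$, the lemma shows that $\nu'\in\mathcal P$ and
$$\Phi(\nu')\geq\Phi(\nu)+2^{-j}\kappa\alpha.$$
This contradicts maximality and proves \eqref{EqVanish}.

By \eqref{EqVanish} and monotonicity, almost surely $\wt_m(g)\to0$ for every $g$ with $f(g)\neq0$. Every point in the support of a weak limit of measures is a limit of points in the supports of these measures. So $\nu$-almost every $f$ is a limit of characters of primitive data satisfying \eqref{EqTight}, and Proposition \ref{PropositionLimit} applies.

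If $\chi$ is indecomposable, almost every ergodic component of $\nu$ has barycenter $\chi$, and we replace $\nu$ by a typical component.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorollaryCriterion}]
Take $\nu$ from Theorem \ref{TheoremB}, and let $\varphi$ be the law of $H_f$. By assumption, almost every $H_f$ has no non-trivial basic character. So $|f|=1$ on $H_f$, and $f$ restricts to a homomorphism $H_f\to\mathbb T$. It is trivial because $H_f$ is perfect. Thus \eqref{EqInduced} reads $\chi=\chi_\varphi$.
\end{proof}

For the next two proofs, let $F$ be a finite subgroup of $U(d)$ and $\chi=\tr$. Let $\psi$ be given by Theorem \ref{TheoremA}, with measure $\nu$ on $\MM(F)$, and put $h(g)=\nu(\{f:g\notin H_f\})$. Then
\begin{equation}\label{EqHamming}
h(g)\leq1-\re\psi(g)\leq C(1-\re\chi(g)).
\end{equation}
If $g_1,\ldots,g_k\in H_f$, then $f=1$ on the commutator subgroup of $\langle g_1,\ldots,g_k\rangle$. So every element $x$ of that commutator subgroup satisfies
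\begin{equation}\label{EqDerived}
1-\re\chi(x)\leq C(1-\re\psi(x))\leq2C\sum_ih(g_i).
\end{equation}

\begin{proof}[Proof of Corollary \ref{CorollaryJordan}]
Let $F=\langle g_1,\ldots,g_k\rangle$. The subspace fixed by $[F,F]$ is $F$-invariant, and $F$ is diagonalizable on it. Its codimension equals $d\cdot\E_{x\in[F,F]}(1-\re\chi(x))$. Now apply \eqref{EqDerived}, \eqref{EqHamming} and the identity $2d(1-\re\chi(g))=\|g-1\|_{HS}^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorollarySofic}]
The function $h_n$ associated with $F_n$ is a convex combination of normalized Hamming lengths of actions on coset spaces. So it is uniformly within $1/n$ of the normalized Hamming length of a single action of $F_n$ on a finite set. By \eqref{EqHamming}, these actions define a homomorphism from the ultraproduct of the $F_n$ to a metric ultraproduct of symmetric groups. By \eqref{EqDerived}, its kernel is abelian. The image of $\Gamma$ is sofic, being a countable subgroup of such an ultraproduct \cite{ES}.
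\end{proof}

The last construction is a limit of wreath products, a familiar source of simple locally finite groups; see \cite{Me}.

\begin{proof}[Proof of Theorem \ref{TheoremC}]
Let $G_1=\alt(5)$. Given a finite perfect group $G_n$, choose a large integer $M$ and put
$$Y=\{1,\ldots,M\}\sqcup G_n,\qquad G_{n+1}=(G_n^M)^Y\rtimes\alt(Y).$$
This group is again perfect. Embed $G_n$ into $G_{n+1}$ as follows. An element $g$ permutes $Y$ by left translation on $G_n$ and fixes $1,\ldots,M$. This permutation is even, because $G_n$ is perfect. Its coordinate at $y\leq M$ is the element of $G_n^M$ with $g$ in place $y$ and $e$ elsewhere. Its coordinates at the points of $G_n$ are trivial.

The normal closure in $G_{n+1}$ of a non-trivial $g\in G_n$ maps onto $\alt(Y)$. By taking double commutators, we see that it contains the perfect base group. So it equals $G_{n+1}$. Hence $G=\bigcup_nG_n$ is simple.

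Let $\Delta_n$ denote either the simplex of characters or the simplex of IRSs of $G_n$, with the $\ell^1$-distance between barycentric coordinates. The restriction maps $\Delta_{n+1}\to\Delta_n$ are affine and do not increase distances. The corresponding simplex of $G$ is their inverse limit.

Let $v_1,\ldots,v_M$ be vertices of $\Delta_n$. In the case of IRSs they are given by coset spaces $G_n/H_y$, and $G_{n+1}$ acts transitively on $Y\times\prod_{y=1}^MG_n/H_y$. In the case of characters they are given by irreducible representations $\rho_y$, and $G_{n+1}$ acts on $\bigoplus_Y(\rho_1\boxtimes\cdots\boxtimes\rho_M)$. This representation is irreducible unless all $\rho_y$ are trivial. Apart from that exception, we obtain a vertex of $\Delta_{n+1}$ whose restriction is
$$\frac{1}{|Y|}\big(v_1+\cdots+v_M+|G_n|\,v_{\rm reg}\big),$$
where $v_{\rm reg}$ corresponds to the regular action. In the exceptional case we use the trivial character of $G_{n+1}$ instead. So we can choose $M$ such that, for both simplices, every point of $\Delta_n$ is within $2^{-n-4}$ of the restriction of a vertex of $\Delta_{n+1}$.

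Start from any $x_n\in\Delta_n$. For $m\geq n$, choose successively vertices $x_{m+1}\in\Delta_{m+1}$ whose restrictions are within $2^{-m-4}$ of $x_m$. Their restrictions converge to a point $x$ of the inverse limit, and $x|_{G_m}$ is within $2^{-m-3}$ of $x_m$.

If $x=(x'+x'')/2$, then the barycentric coordinates of $x'|_{G_m}$ and $x''|_{G_m}$ at the vertex $x_m$ both tend to $1$. Hence $x'=x''$, and $x$ is extreme. Since $n$ and $x_n$ were arbitrary, the extreme points are dense. This proves (1).

For (2), let $x_1$ be the character of the $4$-dimensional representation of $\alt(5)$, and let $g$ be a $5$-cycle. Then $x_1(g)=-1/4$, so the indecomposable character $x$ satisfies $x(g)\leq-3/16$.

On the other hand, a monomial character of $G$ restricts to a monomial character $\psi$ of $\alt(5)$. If $H_f=\alt(5)$, then $f=1$. A uniformly random conjugate of a proper subgroup contains $g$ with probability at most $1/6$. Hence $\psi(g)\geq-1/6>-3/16$, and $x$ is not monomial.
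\end{proof}

\end{document}
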